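\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{leme}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{exs}{Examples}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathbb M}
\newcommand{\U}{\mathbf U}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
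\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\begin{center}
{\Large Kazhdan--Lusztig--Vogan theory and BGG reciprocity for real forms of the general linear supergroup}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\Small{\bf Abstract:} We compute the characters of all irreducible Harish-Chandra modules over the real supergroups $U(p,q|r,s)$, $GL(m|n,\mathbb R)$ and $GL(m|n,\mathbb H)$, for arbitrary infinitesimal character. They are given by the dual canonical basis of a tensor product of two modules over a quantum group, built from the Kazhdan--Lusztig--Vogan $W$-graphs of the two factors of the even subgroup. A BGG reciprocity law identifies the indecomposable projective objects with the canonical basis.}

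{\Small{\bf Key words:} Harish-Chandra modules, Real Lie supergroups, Canonical bases, Deligne categories, BGG reciprocity.}

\section*{Introduction}

A reductive Lie algebra has three classical categories of representations: finite-dimensional modules, highest weight modules, and Harish-Chandra modules of a real form. Their irreducible characters are given by the formula of Weyl, the polynomials of Kazhdan and Lusztig, and the polynomials of Lusztig and Vogan \cite{LV,V3}, respectively.

For Lie superalgebras the first two categories are well understood in the classical basic types. The finite-dimensional characters of $\gl(m|n)$ were found by Serganova \cite{S}, and Brundan \cite{B} expressed them through canonical bases. Gruson and Serganova treated the orthosymplectic case in \cite{GS1}. In \cite{GS2} they proved a general BGG reciprocity law, extending that of Zou \cite{Z}, computed projective modules by translation functors, and asked how such results are related to canonical bases and super duality. For category $\mathcal O$ this relation was established by Cheng, Lam and Wang \cite{CLW}, Brundan, Losev and Webster \cite{BLW}, and Bao and Wang \cite{BW}. It has since been carried over to Whittaker modules and finite $W$-superalgebras \cite{BG,CC,CW}.

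Much less is known about the third category. The closest result is due to Chen and Mazorchuk \cite{CM}. They classify the simple $\gl(m|n)$-modules as the simple quotients $L(Y)$ of Kac modules $M(Y)$, and they reduce to category $\mathcal O$ the ``rough structure'' of these modules, which ignores constituents of smaller growth. To our knowledge, no general character formula for irreducible Harish-Chandra modules was available.

In this paper we prove such a formula for $\gl(m|n)$ and $K=K_1\times K_2$, where $K_1\subset GL_m$ and $K_2\subset GL_n$ are arbitrary symmetric subgroups. This covers the three series of real forms named in the abstract, the superconformal groups $U(2,2|n)$ among them, and also the symmetric pair $(\gl,\mathfrak{osp})$. The $W$-graphs of the two ordinary real groups define modules $\A(K_1)$ and $\A(K_2)$ over a quantum group of type $A$ (Section 2). Twist the second by the diagram automorphism. Theorem \ref{main} states that
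$$\Ch L(Y)=\sum_Z p_{Y,Z}(1)\,\Ch M(Z),$$
where the $p_{Y,Z}(q)$ are the coefficients of the dual canonical basis of the tensor product. They are computed by a finite recursion from the ordinary Kazhdan--Lusztig--Vogan data. Theorem \ref{BGG} gives the corresponding description of projective objects. For the compact form we recover the main theorem of \cite{B}.

The proof compares $\gl(m|n)$ with an ordinary Lie algebra $\gl(m+N)$, for which the analogous formula follows from geometry (Section 3). This general plan is that of super duality \cite{CL,CLW} and of \cite{BLW}. Those works rely on highest weights for the odd factor, and a general Harish-Chandra module has none. Instead, we regard a Harish-Chandra module of $\gl(0|n)$ as a module of rank $-n$, in the spirit of Etingof's representation theory in complex rank \cite{E}. We induce it from a real parabolic subalgebra whose new Levi blocks have generic complex dimension. The infinitesimal character of a principal series is a union of strings, and we show that its composition factors are unchanged when the upper ends of the strings are permuted (Section 4). A similar symmetry of parameters is visible in the cyclotomic oriented Brauer categories of \cite{BCNR}. After a suitable permutation all blocks have large positive integer dimension, and we obtain a representation of an ordinary real group (Section 5). The auxiliary group does not appear in the final formula (Section 6).

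We do not treat the real forms of $\gl(n|n)$ with even part $\gl(n,\C)$, complex supergroups viewed as real ones, or the orthosymplectic series. In the last case one must first find a substitute for Kac modules, as was done for the compact form in \cite{GS2}.

\section{Notation and setting}

The ground field is $\C$. A {\it symmetric subgroup} of $GL_n$ is one of the groups $S(GL_r\times GL_s)$ with $r+s=n$, $O_n$, or $Sp_n$. These are the complexified maximal compact subgroups of $SU(r,s)$, $GL(n,\mathbb R)$ and $GL(n/2,\mathbb H)$. Their Lie algebras lie in $\mathfrak{sl}_n$, so modules may be twisted by any multiple of the trace. A {\it Harish-Chandra module} is a $(\g,K)$-module of finite length on which the centre of the even part of $\g$ acts semisimply. We do not distinguish a module from its parity shift.

Let $V_1$ be an even space of dimension $m$. Let $V_2$ be a space of dimension $n$ which is either odd (the {\it super case}) or even (the {\it even case}). Put
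$$\g=\gl(V_1\oplus V_2)=\fu^-\oplus\fl\oplus\fu,\qquad \fl=\gl(V_1)\oplus\gl(V_2),\qquad \fu^-=V_1\otimes V_2^*.$$
Let $K=K_1\times K_2$ be a product of symmetric subgroups, and let $\rho$ be half the supertrace of $\fl$ on $\fu$. For an $(\fl,K)$-module $Y$ set
$$M(Y)=U(\g)\otimes_{U(\fl\oplus\fu)}(Y\otimes\C_{-\rho})=\bigoplus_{k\geq0}M(Y)_k .$$
We drop the factor $\C_{-\rho}$ when we regard graded components as $\fl$-modules, so that $M(Y)_k=S^k(\fu^-)\otimes Y$. If $Y=Y_1\boxtimes Y_2$ is simple, $M(Y)$ has a unique simple quotient $L(Y)=\bigoplus_k L(Y)_k$.

In the super case $M(Y)$ is the {\it Kac module}. Every simple Harish-Chandra module is then $L(Y)$ for a unique $Y$, which is read off from its lowest component for the grading by $\mathrm{id}_{V_1}$ (compare \cite{CM}). The {\it character} $\Ch X$ is the class of $X$ in the Grothendieck group of $(\fl,K)$-modules, taken degree by degree. In the super case it determines the global character of $X$ on the even real group.

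Let $V$ be a purely even or purely odd space, and let $C$ be the Casimir element of $\gl(V)$ for the supertrace form. For a $\gl(V)$-module $Y$ and $E=V$ or $V^*$, the {\it dot} is the endomorphism
$$x=\tfrac12(C_{Y\otimes E}-C_Y\otimes1)=\Omega+\tfrac12\sdim V$$
of $Y\otimes E$, where $\Omega$ is the split Casimir operator. For $i\in\C$, let $F_iY$ be the generalized $i$-eigenspace of $x$ in $Y\otimes V$, and $E_iY$ the generalized $(-i)$-eigenspace in $Y\otimes V^*$. These {\it translation functors} are exact and biadjoint. Changing the parity of $V$ changes the sign of $C$, and so replaces $E_i,F_i$ by $E_{-i},F_{-i}$.

The dots $x_1,\dots,x_k$ and the permutations, with Koszul signs, define an action of the degenerate affine Hecke algebra $\mathsf D_k$ on $Y\otimes E^{\otimes k}$. For $I\subset\C$ put $E_I=\bigoplus_{i\in I}E_i$. Symmetric polynomials in the dots are central in $\mathsf D_k$, so $E_I^kY$ is a $\mathsf D_k$-stable direct summand of $Y\otimes (V^*)^{\otimes k}$.

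\begin{leme}\label{shap}
There are elements $e_k,\sigma_k\in\mathsf D_k\otimes\mathsf D_k$, depending only on $k$, with the following property. In both the super and the even case, for simple $Y=Y_1\boxtimes Y_2$, their images on
$$(Y_1\otimes V_1^{\otimes k})\boxtimes(Y_2\otimes (V_2^*)^{\otimes k})$$
are isomorphic to $M(Y)_k$ and $L(Y)_k$ respectively.
\end{leme}

\begin{proof}
The displayed module is $Y\otimes(\fu^-)^{\otimes k}$, and we take for $e_k$ the symmetrizer of the diagonal $S_k$. Map this module onto $M(Y)_k$ by $y\otimes f_1\otimes\dots\otimes f_k\mapsto\pm f_k\cdots f_1y$.

Since $\fu$ is dual to $\fu^-$, its action is a map $M(Y)_k\to M(Y)_{k-1}\otimes\fu^-$. When an element of $\fu$ is moved to the right, its commutator with $f_j$ lies in $\fl$ and acts on $f_{j-1}\cdots f_1y$. By invariance of the form, this term is given, up to a sign independent of $j$, by the split Casimir operator of $\fl$ between the $j$-th factor and $Y\otimes\C_{-\rho}\otimes(\fu^-)^{\otimes(j-1)}$, followed by the cycle $c_{jk}$ which moves the $j$-th factor to place $k$. The factor $\C_{-\rho}$ contributes $\frac12(\sdim V_1+\sdim V_2)$. So the action of $\fu$ lifts, up to sign, to
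$$\partial_k=\sum_{j=1}^k(c_{jk}\otimes c_{jk})(x_j\otimes1+1\otimes x_j).$$
A vector of degree $k$ lies in the maximal submodule if and only if $\fu^k$ kills it. Hence we may take $\sigma_k=\partial_1\cdots\partial_k$.
\end{proof}

\section{Categorification by Harish-Chandra modules}

\subsection{Coherent families}
Let $K\subset GL_n$ be a symmetric subgroup. Fix a total order on $\C/\Z$. A {\it class} is a coset $\Lambda\in(\C/\Z)^n$ with weakly increasing coordinates. Its stabilizer $W_\Lambda\subset S_n$ is a Young subgroup. Call $\lambda\in\Lambda$ {\it dominant} if no $\lambda_j-\lambda_{j+1}$ is a negative integer. Dominant elements parametrize infinitesimal characters through the Harish-Chandra isomorphism, and we call the $\lambda_j$ the {\it entries}.

We recall the following facts from \cite[Ch.~7]{V1} and \cite{LV,V3}. For each class $\Lambda$ there are finitely many maps $\Phi_\delta$ from $\Lambda$ to the Grothendieck group of Harish-Chandra modules, each with a set $\tau(\delta)$ of simple reflections of $W_\Lambda$, such that:

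$\bullet$ Tensoring $\Phi_\delta(\lambda)$ with $\C^n$, or with its dual, gives $\sum_j\Phi_\delta(\lambda\pm\varepsilon_j)$.

$\bullet$ For dominant $\lambda$, we have $\Phi_\delta(\lambda)=0$ if some $s\in\tau(\delta)$ fixes $\lambda$. The other $\Phi_\delta(\lambda)$ are the distinct simple modules with infinitesimal character $\lambda$.

$\bullet$ Let $\mathsf H_\Lambda$ be the Hecke algebra of $W_\Lambda$, with $(H_s-q)(H_s+q^{-1})=0$. It acts on the $\mathbb Q(q)$-space $\M_\Lambda$ with basis $C_\delta$ by
\begin{equation}\label{wgraph}
H_sC_\delta=\begin{cases}-q^{-1}C_\delta,& s\in\tau(\delta),\\ qC_\delta+\sum_{\gamma:\,s\in\tau(\gamma)}\mu(\gamma,\delta)C_\gamma,& s\notin\tau(\delta).\end{cases}
\end{equation}
The integers $\mu(\gamma,\delta)$ are the leading coefficients of the Kazhdan--Lusztig--Vogan polynomials. At $q=1$ this is the action $(w\Phi)(\lambda)=\Phi(w^{-1}\lambda)$.

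\subsection{The module $\A(K)$}
Let $\U$ be the quantum group whose Dynkin diagram has vertex set $\C$ and an edge between $i$ and $i+1$. It has generators $E_i,F_i,q^{\pm h_i}$, and as in \cite{L} we use the coproduct
$$\Delta E_i=E_i\otimes1+q^{h_i}\otimes E_i,\qquad \Delta F_i=F_i\otimes q^{-h_i}+1\otimes F_i.$$
Let
$$\Theta=\sum_\nu\Theta_\nu=1-(q-q^{-1})\sum_iF_i\otimes E_i+\cdots$$
be the quasi-$R$-matrix. A tensor product of two modules with bar involutions has the bar involution $\psi(a\otimes b)=\Theta(\bar a\otimes\bar b)$. This operation is associative, and each $\Theta_\nu$ is integral \cite[Ch.~4, 24, 27]{L}.

Let $\V$ be the module with basis $v_a$, $a\in\C$, where $F_iv_{i-1/2}=v_{i+1/2}$, $E_iv_{i+1/2}=v_{i-1/2}$, and $E_i,F_i$ kill the other basis vectors. Let $\V^\Lambda\subset\V^{\otimes n}$ be spanned by the $v_\lambda=v_{\lambda_1}\otimes\dots\otimes v_{\lambda_n}$, $\lambda\in\Lambda$. For $s=(j,j+1)\in W_\Lambda$ put $v_\lambda H_s=v_{s\lambda}$ if $\lambda_j-\lambda_{j+1}>0$, and $v_\lambda H_s=qv_\lambda$ if $\lambda_j=\lambda_{j+1}$. This defines a right action of $\mathsf H_\Lambda$ commuting with $\U$. Moreover $\psi(vH_s)=\psi(v)H_s^{-1}$, and $\psi(v_\lambda)=v_\lambda$ for dominant $\lambda$, see \cite{FKK}. Define
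$$\A(K)=\bigoplus_\Lambda\V^\Lambda\otimes_{\mathsf H_\Lambda}\M_\Lambda .$$

By (\ref{wgraph}), the image of $H_s-q$ is spanned by the $C_\delta$ with $s\in\tau(\delta)$. Hence $\A(K)$ has a basis indexed by the simple Harish-Chandra modules:
$$b_Y=v_\lambda\otimes C_\delta,\qquad\text{where $\lambda$ is dominant and } Y=\Phi_\delta(\lambda).$$
The bar involution of $\A(K)$ is the one fixing this basis. The $\Z[q^{\pm1}]$-span of the basis is stable under divided powers. At $q=1$ it becomes the Grothendieck group, with $E_i,F_i$ acting by the translation functors of an even space.

Let $\A(K)^\natural$ be the twist of $\A(K)$ by the automorphism $E_i\mapsto E_{-i}$, $F_i\mapsto F_{-i}$. It describes in the same way the translation functors of an odd space.

\begin{leme}\label{pos}
(a) The matrix coefficients of $E_i$ and $F_i$ in the basis $\{b_Y\}$ are bar-invariant elements of $\N[q,q^{-1}]$.

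(b) Let $b,b_1$ be basis vectors with $E_ib=0$, $q^{h_i}b=q^2b$ and $E_ib_1\neq0$. Suppose that the coefficient of $b_1$ in $F_ib$ equals $2$ at $q=1$. Then this coefficient is $q+q^{-1}$, and all other coefficients of $F_ib$ are constants.
\end{leme}

\begin{proof}
We use Vogan duality \cite{V4,ABV}. Each block of $\M_\Lambda$ has a dual block, consisting of simple equivariant perverse sheaves on the flag variety of a reductive group with Weyl group $W_\Lambda$. The $W$-graph of the dual block is obtained by complementing the sets $\tau(\delta)$ and transposing $\mu$. Thus the transpose of $H_s+q^{-1}$ is the operator $\pi_s^*\pi_{s*}[1]$ on semisimple complexes. Here $\pi_s$ is the $\mathbb P^1$-bundle of type $s$, and $q$ acts by the shift. The $\delta$ with $\Phi_\delta(\lambda)\ne0$ correspond to the sheaves which come from the partial flag variety $\mathcal B_\lambda$ attached to the stabilizer of $\lambda$.

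Suppose that $i-\frac12$ occurs $k\geq1$ times in the dominant $\lambda$, starting at place $j$. Put $\lambda'=\lambda+\varepsilon_j$. Then
$$F_iv_\lambda=v_{\lambda'}\sum_{e=0}^{k-1}q^{e-k+1}H_jH_{j+1}\cdots H_{j+e-1}.$$
The transpose of this sum is the direct image along a $\mathbb P^{k-1}$-bundle over $\mathcal B_\lambda$. There is a similar formula for $E_iv_{\lambda'}$. So the transposes of $F_i$ and $E_i$ are the two pull-push functors through the smooth projective correspondence between $\mathcal B_\lambda$ and $\mathcal B_{\lambda'}$, shifted so as to commute with Verdier duality. The decomposition theorem gives (a).

These two functors are adjoint up to shift. On each $\mathcal B_\lambda$, the matrix of Poincar\'e series of equivariant $\Ext$ groups between simple perverse sheaves is the identity modulo $q$. The inverse matrices therefore define $\mathbb Q((q))$-valued bilinear forms on the weight spaces of $\A(K)$ such that
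$$(b_Y,b_Z)\in\delta_{Y,Z}+q\Z[[q]],\qquad (F_ia,a')=\kappa\,(a,E_ia').$$
Here $\kappa$ is a power of $q$ depending only on $i$ and the weights.

In (b) we have $E_iF_ib=(q+q^{-1})b$. By (a), this forces $E_ib_1=b$ and forces the coefficient of $b_1$ to be $q+q^{-1}$. Hence
$$(F_ib,F_ib)=(q+q^{-1})(F_ib,b_1).$$
Let $q^{-r}$, $r\geq1$, be the lowest power of $q$ in the coefficients of $F_ib$. The left side begins with $cq^{-2r}$, where $c$ is the sum of the squares of the coefficients of $q^{-r}$. The right side is $(q+q^{-1})^2+O(q^{-r})$. So $r=1$ and $c=1$, which proves (b).
\end{proof}

\subsection{The dual canonical basis}\label{dcb}
Return to $K=K_1\times K_2$. Consider $\A(K_1)\otimes\A(K_2)^\natural$ in the super case and $\A(K_1)\otimes\A(K_2)$ in the even case. For simple $Y=Y_1\boxtimes Y_2$ put $b_Y=b_{Y_1}\otimes b_{Y_2}$, and let $|Y|$ be the sum of the entries of $Y_1$.

The operator $\Theta_\nu$ raises $|Y|$ by the height of $\nu$, and we complete the tensor product in this direction. Then $\psi$ is unitriangular. So there is a unique $\psi$-invariant element
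\begin{equation}\label{ell}
\ell_Y=\sum_Zp_{Y,Z}(q)\,b_Z\ \in\ b_Y+\sum_{|Z|-|Y|\in\Z_{>0}}q\Z[q]\,b_Z .
\end{equation}
Its coefficients are found by induction on the {\it depth} $|Z|-|Y|$, and there are finitely many of each depth. Write $(d_{Y,Z}(q))$ for the inverse of the matrix $(p_{Y,Z}(q))$.

\section{The even case}

The next statement combines known techniques: Hecke modules of spherical subgroups \cite{MS}, induction of $W$-graphs \cite{HY}, and Schur--Weyl duality for canonical bases \cite{FKK}.

\begin{prop}\label{even}
In the even case, $\Ch L(Y)=\sum_Zp_{Y,Z}(1)\Ch M(Z)$, and $d_{Y,Z}(q)\in\N[q]$.
\end{prop}

\begin{proof}
Let $\Lambda_1,\Lambda_2$ be the classes of $Y_1,Y_2$. Merge them into a class $\Lambda$ for $\g$, placing the coordinates of $\Lambda_1$ first within each coset of $\Z$. Then $\V^\Lambda=\V^{\Lambda_1}\otimes\V^{\Lambda_2}$, and $W'=W_{\Lambda_1}\times W_{\Lambda_2}$ is a standard parabolic subgroup of $W_\Lambda$. Below, $w$ runs over the shortest representatives of $W_\Lambda/W'$, and $\delta=(\delta_1,\delta_2)$.

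Let $Q$ be the parabolic subgroup with Lie algebra $\fl\oplus\fu$, and let $Q_u$ be its unipotent radical. Localize $(\g,K\ltimes Q_u)$-modules at a regular dominant $\lambda\in\Lambda$, as in \cite{BB1,BB2}. The $Q$-orbits on the flag variety correspond to the ways of assigning $m$ entries of $\lambda$ to $V_1$. Each orbit is affinely embedded, and it fibres over the flag variety of $\fl$ with $Q_u$-homogeneous fibres.

Let $O_w$ be the orbits for which the entries assigned to $V_1$ form an element of $\Lambda_1$. The simple equivariant twisted $D$-modules on $O_w$ are indexed by $\delta$. Let $\Delta_{w,\delta}$ and $IC_{w,\delta}$ be their $!$-extensions and minimal extensions. The global sections of $\Delta_{w,\delta}$ have the class of $M(\Phi_\delta(w^{-1}\lambda))$. Simple modules attached to the other orbits have $\fl$-constituents in other classes, so they do not occur in $\Delta_{w,\delta}$. In particular $\Delta_{1,\delta}=IC_{1,\delta}$.

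We now use weights. For rational $\lambda$ mixed Hodge modules suffice. In general we use mixed twistor $D$-modules on the base affine space \cite{M1,M2}: every simple holonomic module underlies a pure object, and the usual functors and the decomposition theorem are available.

Let $\M$ have basis $C_{w,\delta}=[IC_{w,\delta}]$, and send a mixed object to $\sum_jq^{-j}[\gr^W_j]\in\M$. Convolution with the standard objects makes $\M$ an $\mathsf H_\Lambda$-module. By the decomposition theorem for the $\pi_s$, the action has the form (\ref{wgraph}). At $q=1$ it is the action of the intertwining functors, that is, coherent continuation.

For $s\in W'$ the orbit $O_1$ is a union of fibres of $\pi_s$, so the $C_{1,\delta}$ span a copy of $\M_{\Lambda_1}\otimes\M_{\Lambda_2}$. Convolution along a reduced word for $w$ gives
\begin{equation}\label{tri}
H_wC_{1,\delta}=[\Delta_{w,\delta}]\in C_{w,\delta}+\sum_{w'<w,\ \delta'}q\N[q]\,C_{w',\delta'},
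\end{equation}
because the kernel of $\Delta_{w,\delta}\to IC_{w,\delta}$ has negative weights. Thus $\M$ is induced from $\M_{\Lambda_1}\otimes\M_{\Lambda_2}$. This identifies $\V^\Lambda\otimes_{\mathsf H_\Lambda}\M$ with the $(\Lambda_1,\Lambda_2)$-summand of $\A(K_1)\otimes\A(K_2)$, and its bar involution with $\psi$.

At $q=1$ the vector $b_Z$ becomes $[M(Z)]$, since $M$ takes coherent families to coherent families. By the translation principle, the nonzero vectors $v_\mu\otimes C_{w,\delta}$ with $\mu$ dominant become the classes of the simple modules. These vectors form a $\psi$-invariant basis.

For dominant $\mu$ we have $v_\mu H_w=q^ev_{w^{-1}\mu}$ with $e\geq0$, and $w^{-1}\mu$ is dominant for $W'$. Inverting (\ref{tri}), we see that $v_\mu\otimes C_{w,\delta}$ lies in the $\Z[q]$-span of the $b_Z$ and is congruent modulo $q$ to $0$ or to some $b_Z$. A $\psi$-invariant element of $\sum_Z q\Z[q]b_Z$ is zero, as one sees from its terms of least depth. So our basis is the basis $\{\ell_Z\}$.

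The simple module with class $\ell_Z|_{q=1}$ has lowest component $Z$, so it is $L(Z)$. The positivity of $d_{Y,Z}$ follows from (\ref{tri}).
\end{proof}

\section{Harish-Chandra modules in complex rank}

\subsection{The categories $\cH_t$}
We use the Deligne categories of \cite{D}. They are additive and Karoubian, their morphisms are linear combinations of Brauer diagrams, and they are semisimple when the parameters are not integers. We need three types.

$\bullet$ In type $U$, $t=(t^+,t^-)$ and $\cK_t=\Rep(GL_{t^+})\boxtimes\Rep(GL_{t^-})$. We put $V=V^+\oplus V^-$, the sum of the two generators.

$\bullet$ In type $O$ (resp.\ $Sp$), $\cK_t$ is generated by an object $V$ of dimension $t$ with a nondegenerate symmetric (resp.\ skew) form.

In this section $\g=V\otimes V^*=\fk\oplus\fs$ denotes the resulting symmetric Lie algebra in $\cK_t$. The subalgebra $\fk$ acts naturally on every object. For $T\in\cK_t$ let
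$$P(T)=U(\g)\otimes_{U(\fk)}T\simeq S(\fs)\otimes T.$$
All quotients of this kind are split by the Poincar\'e--Birkhoff--Witt theorem. They therefore exist as direct sums of objects, and tensor functors preserve them.

Let $\cH_t$ be the category of the $\g$-modules $P(T)$, so that $\Hom(P(T),P(T'))=\Hom_{\cK_t}(T,S(\fs)\otimes T')$. An {\it $\cH_t$-module} is a contravariant linear functor $\cM$ from $\cH_t$ to finite-dimensional vector spaces. We write $\cM(T)$ for $\cM(P(T))$.

A {\it word} is a tensor product of copies of $V$ and $V^*$. Let $T_d$ be the sum of all words of length at most $d$, and put $A_t(d)=\End P(T_d)$. This algebra has a basis which does not depend on $t$.

For a word $E$ we have $P(T)\otimes E^*\simeq P(T\otimes E^*)$. So we can define an $\cH_t$-module $\cM\otimes E$ by $T\mapsto\cM(P(T)\otimes E^*)$. The Casimir element acts on all $\cH_t$-modules. Hence dots, translation functors and the action of $\mathsf D_k$ are defined as in Section 1. If $E$ has length $e\leq d$, then $(\cM\otimes E)(T_{d-e})$, with all these operators, is obtained from the $A_t(d)$-module $\cM(T_d)$ by an exact functor.

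A {\it realization} is a purely even or purely odd vector space of superdimension $t$, with a decomposition or a form of the given type. Its automorphism group $K$ is $GL_r\times GL_s$, orthogonal or symplectic. (On an odd space, type $O$ gives the symplectic group and type $Sp$ the orthogonal group.) A Harish-Chandra module $Y$ of a realization gives the $\cH_t$-module
$$\cM_Y(T)=\Hom_K(T,Y).$$
The functor $Y\mapsto\cM_Y$ is exact and commutes with the operations above.

By classical invariant theory, $\cK_t\to\Rep K$ is full and every simple $K$-module occurs in a word. The realization of $P(T)$ is a projective $(\g,K)$-module. Consequently, if $Y$ is simple, then $\cM_Y$ is simple, and $\cM_Y(T_d)$ is either zero or a simple $A_t(d)$-module which determines $Y$.

\subsection{Parabolic induction}
Let $u,w\in\C$, and put $\tau=u-w$ and $z=(u+w)/2$. Let $\cX_\tau$ be $\Rep(GL_\tau)$ in type $U$ and $\cK_\tau$ in the other types. Denote its generator by $X$. In $\cK_t\boxtimes\cX_\tau$ set ${V'}^\pm=V^\pm\oplus X$ in type $U$, and $V'=V\oplus X$ otherwise. This defines a tensor functor $\res:\cK_{t'}\to\cK_t\boxtimes\cX_\tau$.

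Let $h\in\End V'$ be zero on $V$. In type $U$ it exchanges the two copies of $X$, and otherwise it is the identity on $X$. Then $h$ lies in $\fs'$. Its eigenvalues lie in $\{0,\pm1\}$, and each eigenspace with nonzero eigenvalue is a copy of $X$.

Let $\fm=\g\oplus\fm_X$ be the centralizer of $h$ in $\g'$. Let $\fn$ be the sum of the positive eigenspaces of $\mathrm{ad}\,h$, and $\fp=\fm\oplus\fn$. Then $\g'=\fp+\fk'$ and $\fp\cap\fk'=\fm\cap\fk'$. Define $P_\fm$ and $\cH(\fm)=\cH_t\boxtimes\cH(\fm_X)$ as above, using the subalgebra $\fm\cap\fk'$.

Let $W$ be a $\fp$-module in $\cK_t\boxtimes\cX_\tau$ extending the natural action of $\fm\cap\fk'$. The Poincar\'e--Birkhoff--Witt theorem identifies the $\fn$-coinvariants of $\res P(T)\otimes W^*$ with $P_\fm(\res T\otimes W^*)$. Let $\rho_\fn$ be half the trace of $\fm$ on $\fn$, which vanishes on $\fm\cap\fk'$. For an $\cH(\fm)$-module $\cN$ define an $\cH_{t'}$-module by
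$$\cI(\cN,W)(T)=\cN\big((\res P(T)\otimes W^*)_\fn\otimes\C_{-\rho_\fn}\big)\simeq\cN(\res T\otimes W^*).$$
This is exact in $\cN$. It is also exact on sequences of $\fp$-modules $W$ which split in the underlying category. From the definition,
\begin{equation}\label{tensor}
\cI(\cN,W)\otimes E=\cI(\cN,W\otimes E),\qquad \cI(\cN,W)=\cI(\cN\otimes W,\one)\ \text{ if }\fn W=0,
\end{equation}
where $E$ is a word in $V'$ and its dual. By the usual computation of the Harish-Chandra projection, the Casimir element of $\g'$ acts on $\cI(\cN,\one)$ as the Casimir element of $\fm$ plus a constant.

The character $\xi\mapsto z\tr(h\xi)$ of $\fm_X$ gives an $\cH(\fm_X)$-module $\chi_z$ with $\chi_z(T)=\Hom_{\cX_\tau}(T,\one)$. We define an exact functor from $\cH_t$-modules to $\cH_{t'}$-modules by
$$\Ind_{u,w}\cM=\cI(\cM\boxtimes\chi_z,\one).$$
Using diagram bases, the space $(\Ind_{u,w}\cM)(T_d)$ does not depend on $(u,w)$, and it contains $\cM(T_d)$ as a subspace. The basis elements of $A_{t'}(d)$ act on it by matrices which are polynomial in $(u,w)$.

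\begin{leme}\label{trans}
Let $I\subset\C$ contain none of $\pm u,\pm w$. Then $\Ind=\Ind_{u,w}$ commutes with $E_i$ and $F_i$ for $i\in I$. The resulting isomorphism $E_I^k\Ind\cM\simeq\Ind E_I^k\cM$ is $\mathsf D_k$-linear.
\end{leme}

\begin{proof}
Put $\cN=\cM\boxtimes\chi_z$. The eigenvalues of $h$ define $\fp$-submodules $W_1\subset W_2\subset {V'}^*$ with $W_2/W_1=V^*$. By (\ref{tensor}) they give a filtration of $(\Ind\cM)\otimes {V'}^*$. The dot preserves this filtration and acts on the quotients as the dot for $\fm$.

On the quotients coming from $X^*$ the dot is the scalar $\mp z+\tau/2$, which is $-w$ or $u$. Hence $E_I\Ind\cM$ lies in $\cI(\cN,W_2)$. It projects isomorphically onto $\Ind E_I\cM\subset\cI(\cN,V^*)$, compatibly with the dot. The argument for $F_i$ is the same.

In particular, $E_I^k\Ind\cM$ lies in $\cI(\cN,W_2\otimes({V'}^*)^{\otimes(k-1)})$. It is stable under $S_k$, so it lies in $\cI(\cN,W_2^{\otimes k})$. The $k$-fold iterate of our isomorphism is induced by the projection $W_2^{\otimes k}\to(V^*)^{\otimes k}$. It therefore commutes with permutations as well as with dots.
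\end{proof}

\begin{leme}\label{simple}
Let $\tau\notin\Z$, and let $\cM_1,\dots,\cM_r$ be pairwise non-isomorphic simple $\cH_t$-modules. For $z$ outside a countable set, the modules $\Ind_{u,w}\cM_j$ are simple and pairwise non-isomorphic.
\end{leme}

\begin{proof}
Fix $d$. Put $A=A_{t'}(d)$, $B=\End P_\fm(\res T_d)$ and $N_j=(\cM_j\box\chi_0)(\res T_d)$. Since $\cX_\tau$ is semisimple, $\chi_0$ is simple. So $B$ maps onto $\bigoplus_j\End N_j$.

Taking coinvariants gives a homomorphism $\varphi:A\to B$. The action of $A$ on $(\Ind_{u,w}\cM_j)(T_d)=N_j$ is through $\alpha_z\varphi$, where $\alpha_z$ is the automorphism of $B$ induced by $\xi\mapsto\xi+z\tr(h\xi)$ on $U(\fm)$. It suffices to show that $A$ maps onto $\bigoplus_j\End N_j$ for all but finitely many $z$.

Filter $A$ and $B$ by degree. By means of the trace form, $\gr A$ and $\gr B$ consist of equivariant matrix-valued polynomial functions on $\fs'$ and on $\fm\cap\fs'$. Let $\hbar=1/z$. The map $\alpha_{1/\hbar}\varphi$ induces a $\C[\hbar]$-linear map of Rees algebras
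$$\widetilde A=\bigoplus_k\hbar^kA_{\leq k}\longrightarrow\widetilde B=\bigoplus_k\hbar^kB_{\leq k}.$$
Modulo $\hbar$ it sends a function $f$ to $\xi\mapsto f(h+\xi)$.

We claim that this last map is surjective modulo terms of degree $>k$, for every $k$. The morphisms of $\cK_t\boxtimes\cX_\tau$ between restricted objects are spanned by diagrams of $\cK_{t'}$ with polynomials in $h$ inserted on the strands. So an element of $\gr B$ is a linear combination $g(h,\xi)$ of such diagrams with $h$ and $\xi$ inserted. Choose a polynomial $\pi$ with $\pi(y)\equiv j$ modulo $(y-j)^{k+1}$ for $j=0,\pm1$. Since $\xi$ commutes with $h$, we have $\pi(h+\xi)\equiv h$ modulo terms of degree $>k$. Then $f(\eta)=g(\pi(\eta),\eta-\pi(\eta))$ is a preimage, and the claim follows.

As $\hbar$ is nilpotent on $\widetilde B/\widetilde B_{>k}$, the map $\widetilde A\to\widetilde B/\widetilde B_{>k}$ is onto. Thus for every $b\in B_{\leq k}$ there is $f\in A[\hbar]$ with
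$$\hbar^{-k}\alpha_{1/\hbar}\varphi(f)\in b+\hbar B[\hbar].$$
Apply this to elements $b$ which lift a basis of $\bigoplus_j\End N_j$. The resulting operators form a basis for all but finitely many $\hbar$.
\end{proof}

\subsection{Principal series}
In types $O$ and $Sp$, let $\Pi_0$ be the $\cH_0$-module given by the trivial representation of the realization $V=0$. In type $U$, fix $e\in\Z$, choose $u_0\in\C$, and let $\Pi_0(T)=\Hom_{\cK_t}(T,\one)$ be the trivial module for $t^\pm=u_0\pm e/2$. Put
$$\Pi(\mathbf u,\mathbf w)=\Ind_{u_l,w_l}\cdots\Ind_{u_1,w_1}\Pi_0 .$$
The list $\mathbf u$ of {\it upper ends} consists of $u_1,\dots,u_l$, together with $u_0$ in type $U$. The total parameter $t$ is symmetric in $\mathbf u$.

Fix $d$. Call the parameters {\it ordinary} if the $u_j-w_j$ are even integers, the $u_0\pm e/2$ are integers, and all these numbers are sufficiently large in terms of $d$. Ordinary parameters are Zariski dense.

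For ordinary parameters, the diagrams of the relevant size form bases of the corresponding spaces of invariants. By Frobenius reciprocity, $\Pi(\mathbf u,\mathbf w)(T_d)=\cM_R(T_d)$ for a spherical degenerate principal series $R$ of an even realization. The entries of $R$ are the strings
\begin{equation}\label{strings}
u_j-\tfrac12,\ u_j-\tfrac32,\ \dots,\ w_j+\tfrac12\qquad(1\leq j\leq l).
\end{equation}
In type $U$ we must add their negatives and the string $u_0-\frac12,\dots,-u_0+\frac12$.

\begin{leme}\label{exchange}
For arbitrary complex parameters, the composition factors of the $A_t(d)$-module $\Pi(\mathbf u,\mathbf w)(T_d)$ do not change when the upper ends are permuted.
\end{leme}

\begin{proof}
The algebra $\gr A_t(0)$ is spanned by closed diagrams, so it is generated by the functions $\tr\xi^k$ on $\fs$. (In type $U$, the traces of $\xi^k$ on $V^+$ and on $V^-$ agree for $k>0$.) Thus $A_t(0)$ is generated by the Gelfand invariants in the centre of $U(\g)$.

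These act on the line $\Pi(\mathbf u,\mathbf w)(\one)$ by polynomials in the parameters. For ordinary parameters, the eigenvalues are universal polynomials in the rank and in the power sums of the entries. The $k$-th power sum of a string (\ref{strings}) is $\beta_k(u_j)-\beta_k(w_j)$, where the polynomial $\beta_k$ satisfies $\beta_k(y+\frac12)-\beta_k(y-\frac12)=y^k$. Hence the power sums of all the entries are symmetric in $\mathbf u$. By density, the character of $A_t(0)$ is symmetric in $\mathbf u$ for all parameters.

For generic $u_0$ the module $\Pi_0$ is simple. By Lemma \ref{simple}, $\Pi(\mathbf u,\mathbf w)(T_d)$ is simple for some parameters, hence on a dense open set. A simple $A_t(d)$-module whose $\one$-component is nonzero is determined by the action of the corner algebra $A_t(0)$ on this component. So on a dense open set the module is isomorphic to its permuted version.

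The traces of the basis elements of $A_t(d)$ on the two modules are polynomial in the parameters, so they agree everywhere. In characteristic zero, traces determine composition factors.
\end{proof}

\section{From an odd space to an even space}

In this section $V$ is odd of dimension $n$, the group $K\subset GL_n$ is a symmetric subgroup, and $Y_0$ is a simple Harish-Chandra module. The {\it labels} of a simple module are its entries if the space is even, and their negatives if it is odd.

Let $J\subset\C$ be a finite set containing the labels of $Y_0$. Assume that $J$ meets each coset of $\Z$ in an interval which is empty or has more than $n$ elements. Put $I=\{i: i-\frac12,\ i+\frac12\in J\}$, and let $\U_I\subset\U$ be the corresponding subalgebra. An {\it $I$-translate} of a module is its image under a composite of functors $E_i,F_i$ with $i\in I$. Let $\cS$ be the finite set of composition factors of $I$-translates of $Y_0$.

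\begin{prop}\label{transfer}
For every $k\geq0$ there are an even space $V'$, a symmetric subgroup $K'\subset GL(V')$, and an injection $Y\mapsto Y'$ from $\cS$ to the simple $(\gl(V'),K')$-modules, with the following properties. Let $\cS'$ be the image, and let $\cT$ be the set of all other composition factors of $I$-translates of members of $\cS'$.

(a) If $\Xi=E_i$ or $F_i$ with $i\in I$, then $[\Xi Y':Z']=[\Xi Y:Z]$ for $Y,Z\in\cS$.

(b) All composition factors of $I$-translates of members of $\cT$ lie in $\cT$.

(c) Let $j\leq k$ and $\eta\in\mathsf D_j\otimes\mathsf D_j$. Let $Y_1,Z_1$ be simple $(\gl(V_1),K_1)$-modules, and put $N=Y_1\otimes V_1^{\otimes j}$. Then for $Y,Z\in\cS$,
$$[\eta(N\boxtimes E_I^jY'):Z_1\boxtimes Z']=[\eta(N\boxtimes E_I^jY):Z_1\boxtimes Z].$$
\end{prop}

\begin{proof}
If $K=S(GL_r\times GL_s)$, we first twist by a multiple of the supertrace so that $GL_r\times GL_s$ acts. This only shifts all dots, and we undo the twist on $\gl(V')$ at the end. So $V$ is a realization, and each $Y\in\cS$ gives a simple $\cH_t$-module $\cM_Y$. Choose $d_0$ such that $\cM_Y(T_{d_0})\neq0$ for all $Y\in\cS$. Let $d$ be a large integer, to be specified below.

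{\it Step 1: principal series.} By Casselman's subrepresentation theorem \cite{CaM}, $Y_0$ embeds in a representation induced from a finite-dimensional simple module of a minimal parabolic subgroup. Up to a character of the split central torus of the Levi subgroup, this module occurs in a word. So there are a spherical principal series $R_0$ and a finite sum of words $E$ such that every $Y\in\cS$ is a subquotient of $R_0\otimes E$.

The Levi blocks of $R_0$ are odd spaces, of superdimension $-2$ in type $O$ and $-1$ in the other types. In type $U$ there is also a compact block, of superdimension $-|r-s|$. Diagrams span the invariants of these blocks. Hence $\cM_{R_0}$ is a quotient of some $\Pi=\Pi(\mathbf u,\mathbf w)$, and every $\cM_Y$ is a subquotient of $\Pi\otimes E$.

{\it Step 2: construction of $Y'$.} For each upper end $u_j$ introduce new parameters $(u_j',w_j')$. Let $\Ind$ be the composite of the functors $\Ind_{u_j',w_j'}$. Impose the following two conditions:

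$\bullet$ none of the $\pm u'_j,\pm w_j'$ lies in $I$;

$\bullet$ the modules $(\Ind\cM_Y)(T_d)$, $Y\in\cS$, are simple and pairwise non-isomorphic.

\noindent Both conditions are Zariski open, and the second can be satisfied by Lemma \ref{simple}.

Now $\Ind\Pi$ is again a principal series. Exchange each $u_j$ with $u_j'$. The new blocks are $(u_j',w_j)$ and $(u_j,w_j')$, and in type $U$ the new initial parameter is $u_0'$. The values of $(\mathbf u',\mathbf w')$ for which these parameters are ordinary are Zariski dense. So we can choose such values satisfying the two conditions. Here we take ``ordinary'' relative to $d$ plus the maximal length of a word in $E$.

Let $R$ be the resulting degenerate principal series of an even realization $(V',K')$. Let $E'$ be the sum of words $E$ with $V$ replaced by $V'$. By (\ref{tensor}), $\Ind\cM_Y$ is a subquotient of $(\Ind\Pi)\otimes E'$. By Lemma \ref{exchange}, the latter module has the same composition factors on $T_d$ as $\cM_{R\otimes E'}$. Hence there is a unique composition factor $Y'$ of $R\otimes E'$ such that
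\begin{equation}\label{match}
\cM_{Y'}(T_d)\simeq(\Ind\cM_Y)(T_d).
\end{equation}

{\it Step 3: proof of (a) and (c).} Let $\Xi$ be a composite of $j\leq d-d_0$ functors $E_i,F_i$ with $i\in I$. Lemma \ref{trans} and (\ref{match}) give
\begin{equation}\label{match2}
\cM_{\Xi Y'}(T_{d-j})\simeq(\Ind\cM_{\Xi Y})(T_{d-j}).
\end{equation}
The modules $\cM_{Z'}(T_{d-j})\simeq(\Ind\cM_Z)(T_{d-j})$, $Z\in\cS$, are nonzero, simple and distinct. Thus $[\Xi Y':Z']=[\Xi Y:Z]$, and every other composition factor of $\Xi Y'$ vanishes on $T_{d-j}$. This proves (a).

For $\Xi=E_I^j$ the isomorphism (\ref{match2}) is $\mathsf D_j$-linear. Tensor it with $N$ and take the image of $\eta$. All the functors applied to the second factor are exact, so (c) follows by comparing composition factors over $(\gl(V_1),K_1)$ and $A_{t'}(d-j)$.

{\it Step 4: proof of (b).} The number of strings of $R$ depends neither on $d$ nor on $(\mathbf u',\mathbf w')$. So the number of entries of $Y'$ lying in $J$ is bounded by some $D$ which does not depend on these choices. At $q=1$, the operators $E_i,F_i$, $i\in I$, act on the span of $\cS'\cup\cT$ through their image in $\End\bigoplus_{a\leq D}(\C^J)^{\otimes a}$. This image is a finite-dimensional algebra. It is spanned by monomials of length at most $c$, for some $c$ depending only on $J$ and $D$.

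Take $d>d_0+c+k$. Every $X\in\cT$ occurs in some $\Xi Y'$ with $\Xi$ of length at most $c$. By Step 3, $X$ vanishes on $T_{d-c}$. So $E_iX$ and $F_iX$ vanish on $T_{d_0}$, and have no composition factor in $\cS'$. This proves (b).
\end{proof}

By Lemma \ref{pos}(a), a matrix coefficient of $E_i$ or $F_i$ which vanishes at $q=1$ is zero. Hence $\cS$ spans a $\U_I$-submodule $\A_\cS\subset\A(K)^\natural$. Similarly, $\cT$ and $\cS'\cup\cT$ span $\U_I$-submodules $\A_\cT\subset\A_{\cS'\cup\cT}$ of $\A(K')$.

\begin{prop}\label{quantum}
The map $b_Y\mapsto b_{Y'}$ is an isomorphism of $\U_I$-modules $\A_\cS\to\A_{\cS'\cup\cT}/\A_\cT$.
\end{prop}

\begin{proof}
Call the map $f$. By Proposition \ref{transfer}(a) it is an isomorphism at $q=1$. In particular it preserves weights.

To simplify notation, twist both modules by $\natural$ and replace $I,J$ by $-I,-J$. Then $\A_\cS\subset\A(K)$ is a module over a tensor product of $q$-Schur algebras, one for each interval of $J$. The target has the same character, so it is a module over the same algebra. We regard weights as multisets of $n$ elements of $J$.

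Suppose that $E_i$ or $F_i$ moves an element which occurs exactly once in the weight. We call this a {\it simple move}. A simple move takes $v_\lambda$ to $v_{\lambda'}$, with $\lambda$ and $\lambda'$ dominant. So on $\A_\cS$ its matrix has entries $0$ and $1$. The same is then true on the target at $q=1$, and hence for all $q$ by Lemma \ref{pos}(a). Thus $f$ commutes with simple moves.

Choose a weight $\omega$ without repetitions whose elements are consecutive in each interval. Let $i\pm\frac12$ both occur in $\omega$. Then $E_i$ is a simple move on the $\omega$-weight space. Let $b_Y=E_ib_Z$ be a nonzero image of a basis vector. We have $E_ib_Y=0$ and $q^{h_i}b_Y=q^2b_Y$. By (\ref{wgraph}), $F_ib_Y$ is $(q+q^{-1})b_Z$ plus an integer combination of other basis vectors.

We claim that $E_iY'=0$. Otherwise $E_iY'$ has a simple submodule $X$, which lies in $\cT$ by Proposition \ref{transfer}(a). By adjunction $Y'$ is a quotient of $F_iX$, contrary to Proposition \ref{transfer}(b). Lemma \ref{pos}(b) now applies to $b_{Y'}$ and $b_{Z'}$, and gives $f(F_ib_Y)=F_if(b_Y)$.

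So $f$ commutes with these operators $F_iE_i$ on the $\omega$-weight space. They generate the corner of the Schur algebra at $\omega$, which is the Hecke algebra, see \cite{DG}. Over $\mathbb Q(q)$, passing to this weight space is an equivalence of categories. Hence there is a $\U_I$-isomorphism $f'$ which agrees with $f$ in weight $\omega$.

Every weight $\lambda$ is reached from $\omega$ by simple moves. Indeed, match the elements of $\omega$ and $\lambda$ in increasing order within each interval. First move up those which must increase, starting with the largest. Then move down those which must decrease, starting with the smallest. The composite takes $v_\omega\otimes C_\delta$ to $v_\lambda\otimes C_\delta$. If the latter is a basis vector of $\A_\cS$, so is the former, by adjunction. Both $f$ and $f'$ commute with simple moves, so $f=f'$.
\end{proof}

\section{Characters of simple and projective modules}

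We return to the super case: $\g=\gl(m|n)$ and $K=K_1\times K_2$. The polynomials $p_{Y,Z}$ and $d_{Y,Z}$ are those defined in subsection \ref{dcb} from $\A(K_1)\otimes\A(K_2)^\natural$.

\begin{theo}\label{main}
For every simple Harish-Chandra module $Y$ of the even part of $\g$, one has
$$\Ch L(Y)=\sum_Zp_{Y,Z}(1)\Ch M(Z).$$
Equivalently, $[M(Y):L(Z)]=d_{Y,Z}(1)$. Moreover, $d_{Y,Z}(q)\in\N[q]$.
\end{theo}

\begin{proof}
Fix $Y=Y_1\boxtimes Y_2$ and $k\geq0$. We compare the components of degree $k$.

Choose $J$ as in Section 5, containing $a+e$ for every label $a$ of $Y_1$ or $Y_2$ and every integer $e$ with $|e|\leq k$. Apply Proposition \ref{transfer} to $Y_0=Y_2$. For $Z=Z_1\boxtimes Z_2$ with $Z_2\in\cS$, put $Z'=Z_1\boxtimes Z_2'$. We compare $\g$ with the ordinary Lie algebra $\gl(V_1\oplus V')$ and the subgroup $K_1\times K'$.

The recursions for the terms of depth at most $k$ in $\ell_Y$ and $\ell_{Y'}$ involve only those $\Theta_\nu$ with $\nu$ supported in $I$. Indeed, the others kill the first tensor factor, by the choice of $J$. These recursions are compatible with $\U_I$-submodules and quotients spanned by basis vectors. So in depth at most $k$, the polynomial $p_{Y',X}$ vanishes unless the second factor of $X$ lies in $\cS'\cup\cT$, and Proposition \ref{quantum} gives
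\begin{equation}\label{same}
p_{Y',Z'}=p_{Y,Z},\qquad d_{Y',Z'}=d_{Y,Z}.
\end{equation}
The positivity of $d_{Y,Z}$ now follows from Proposition \ref{even}. That proposition also gives
\begin{equation}\label{big}
[L(Y')_k]=\sum_{j=0}^k\ \sum_{|X|-|Y'|=j}p_{Y',X}(1)\,[M(X)_{k-j}].
\end{equation}

Let $G=G_1\boxtimes G_2$ be simple, with $G_2\in\cS$. We take the multiplicity of $G'$ in (\ref{big}).

The weights of the members of $\cS'\cup\cT$ differ by elements of the root lattice of $I$. Hence, for $X_2\in\cS'\cup\cT$, all occurrences of $G_2'$ in $X_2\otimes({V'}^*)^{\otimes j}$ lie in the summand $E_I^jX_2$. By Proposition \ref{transfer}(b), the terms of (\ref{big}) with $X_2\in\cT$ contribute nothing.

On the super side, let $Z$ have depth $j$ and $p_{Y,Z}\neq0$. Then $Z_2\in\cS$, and $Z_2\otimes(V_2^*)^{\otimes(k-j)}=E_I^{k-j}Z_2$ by the choice of $J$. Apply Proposition \ref{transfer}(c) to the elements $\sigma_k$ and $e_{k-j}$ of Lemma \ref{shap}. We obtain
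$$[L(Y')_k:G']=[L(Y)_k:G],\qquad [M(Z')_{k-j}:G']=[M(Z)_{k-j}:G].$$
Together with (\ref{same}) and (\ref{big}), this shows that $G$ has the same multiplicity on both sides of
$$[L(Y)_k]=\sum_{j=0}^k\ \sum_{|Z|-|Y|=j}p_{Y,Z}(1)\,[M(Z)_{k-j}].$$
Simple modules whose second factor is not in $\cS$ occur on neither side. This proves the character formula. The characters of the $L(Z)$ are linearly independent, by their lowest components, so the multiplicity formula follows by inversion.
\end{proof}

Since $L(Y)_k=0$ for $k>mn$, only the finitely many $p_{Y,Z}$ of depth at most $mn$ are needed to compute $\Ch L(Y)$.

For noncompact forms, projective covers exist in general only as inverse limits of Harish-Chandra modules. Let $P_Y$ be the projective cover of $L(Y)$ in this sense, and let $P_Z^0$ be the projective cover of $Z$ over $(\fl,K)$.

\begin{theo}\label{BGG}
The object $P_Y$ has a finite filtration with quotients of the form $M(P^0_Z)$, and
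$$(P_Y:M(P_Z^0))=[M(Z):L(Y)]=d_{Z,Y}(1).$$
Thus, if the $M(P_Z^0)$ are identified with the basis dual to $\{b_Z\}$, the $P_Y$ are the values at $q=1$ of the canonical basis, that is, of the basis dual to $\{\ell_Y\}$.
\end{theo}

\begin{proof}
The object $P_Y$ is a direct summand of $U(\g)\otimes_{U(\fl)}(P_Y^0\otimes\C_{-\rho})$. So it has finitely many nonzero degrees, it is free over $U(\fu^-)$, and $P_Y/\fu^-P_Y$ is a finite direct sum of objects $P^0_Z\otimes\C_{-\rho}$. Filter $P_Y$ by the submodules generated in degrees at most $j$. The quotients are induced from the homogeneous components of $P_Y/\fu^-P_Y$, and this gives the required filtration.

Let $M^\vee(Z)$ be the module coinduced from the $(\fl\oplus\fu^-)$-module $Z\otimes\C_{-\rho}$. The number of summands $P_Z^0\otimes\C_{-\rho}$ in $P_Y/\fu^-P_Y$ is
$$\dim\Hom_\g(P_Y,M^\vee(Z))=[M^\vee(Z):L(Y)].$$
Since $\fu^*\simeq\fu^-$, the modules $M^\vee(Z)$ and $M(Z)$ have the same character. Theorem \ref{main} completes the proof.
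\end{proof}

\begin{exs}
1) Let $K=SL_m\times SL_n$. Every $\M_\Lambda$ is zero or the sign representation. The integral part of $\A(K_1)\otimes\A(K_2)^\natural$ is the tensor product of the $m$-th exterior power of the natural module and the $n$-th exterior power of its dual. Theorem \ref{main} is then Brundan's theorem \cite{B}.

2) Let $K=O_2\times O_2$, which corresponds to $GL(2|2,\mathbb R)$. For $a,b\in\Z$ let $Y(a,b)$ be the principal series of $GL(2,\mathbb R)$ obtained by normalized induction from $t_1^at_2^b$. These modules are irreducible, have no highest weight, and form a coherent family with empty $\tau$. In $\A(O_2)$ and in $\A(O_2)^\natural$ respectively,
$$F_{1/2}\,b_{Y(0,0)}=(q+q^{-1})b_{Y(1,0)},\qquad E_{1/2}\,b_{Y(0,0)}=(q+q^{-1})b_{Y(0,-1)}.$$
Put $Y=Y(0,0)\boxtimes Y(0,0)$ and $Z=Y(1,0)\boxtimes Y(0,-1)$. The coefficient of $b_Z$ in $\psi(b_Y)$ is $-(q-q^{-1})(q+q^{-1})^2$. Hence $p_{Y,Z}=-q-q^3$ and $[M(Y):L(Z)]=2$. In contrast with the compact form, Kac modules need not be multiplicity free.
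\end{exs}

\end{document}
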